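# The Selfishness Function of Undirected Multicast Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the price of stability of undirected multicast games with fair cost sharing, for every degree of altruism. Suppose that each of $n$ players adds $\alpha$ times the social cost to her own cost. Then the worst-case price of stability is
$$\Theta\Big(1+\log\frac{H_n+\alpha}{1+\alpha}\Big).$$
For selfish players it is therefore $\Theta(\log\log n)$. The best published lower bound was $1.862$, and the true value had been conjectured to be constant. It also follows that the price of stability stays bounded only if $\alpha=\Omega(\log n)$.

The lower bound is the main contribution. It rests on an enforcement theorem: a tree that is robustly greedy can be imposed on all Nash equilibria by auxiliary players of negligible total cost. The upper bound adapts a recent argument of Mamageishvili.

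## 1 Introduction

In a network design game each player connects her terminals by a path, and the users of an edge share its cost equally. Anshelevich et al. (2008) proved that the price of stability of these games is at most the harmonic number $H_n$ and that this is tight for directed graphs. They left the undirected case open. Much of the later work concerns *multicast* games, in which all players connect to a common root. Freeman, Haney and Panigrahi (2016) describe their price of stability as the main open problem of the area.

Apt and Schäfer (2014) asked how much concern for others is needed to remove such inefficiency. In the altruistic version $G(\alpha)$ of a game $G$, each player adds $\alpha$ times the social cost to her own cost. The *selfishness level* is the infimum of the $\alpha$ for which a social optimum is an equilibrium. They also proposed the finer *selfishness function*, which maps $\alpha$ to the price of stability of $G(\alpha)$, and asked for it to be determined for fair cost sharing games. We find the worst-case order of this function for undirected multicast games. The value $\alpha=0$ is the classical problem.

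The obstacle to a lower bound is inertia. A large group that shares a path pays little per member, so no member wants to open a new path alone. Hence a cheap network tends to be an equilibrium even when groups would gain by leaving it together.

We overcome inertia with auxiliary players who react to a group on a wrong route. Some of them settle along that route. Their departure from home drives others out, who open the right route in tiny steps. Once no group is on a wrong route, they all go home. The auxiliary players are expensive to connect, but they serve so many copies of one network that their cost does not matter.

### 1.1 Our Contributions

Write $\beta(n,\alpha):=(H_n+\alpha)/(1+\alpha)$.

1. We show (in Section 2) that the price of stability of an altruistic multicast game is $O(1+\log\beta(n,\alpha))$.

   For $\alpha=0$ this is due to Mamageishvili (2026), and we follow his proof.

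2. We prove (in Section 3) an enforcement theorem.

   It applies to any tree built in levels in which each new path beats its alternatives by a factor $1+\varepsilon$. It yields a game all of whose equilibria use copies of that tree. With $L$ levels, $\log n$ grows only as $2^{O(L)}$ times a polynomial in the size of the network.

3. We construct (in Section 4) such a tree that costs $\Omega(L)$ times the optimum, with $\varepsilon$ independent of $L$.

   This gives the matching lower bound. Table 1 summarizes the results.

| Undirected games | Earlier lower bound | Earlier upper bound | This paper |
|---|---|---|---|
| Multicast, $\alpha=0$ | $1.862$ | $O(\log\log n)$ | $\Theta(\log\log n)$ |
| Multicast, any $\alpha$ | – | $\beta(n,\alpha)$ | $\Theta(1+\log\beta(n,\alpha))$ |
| Arbitrary terminal pairs, $\alpha=0$ | $348/155$ | $O((\log\log n)^2)$ | $\Omega(\log\log n)$ |

*Table 1: Worst-case price of stability.*

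### 1.2 Related Work

In *broadcast* games every vertex is a terminal. For them, bounds of Fiat et al. (2006) and Lee and Ligett (2013) were followed by a constant bound of Bilò, Flammini and Moscardelli (2013). Freeman et al. (2016) extended the constant bound to quasi-bipartite multicast games. Lee and Ligett also gave evidence for a constant bound beyond broadcast games. For all multicast games Li (2009) proved $O(\log n/\log\log n)$. The two upper bounds for $\alpha=0$ in Table 1 are due to Mamageishvili (2026), and the constant lower bounds to Bilò, Caragiannis, Fanelli and Monaco (2013).

Closest to our lower bound is the work of Kawase and Makino (2013). They showed that equilibria of minimum potential can cost $\Omega(\sqrt{\log\log n})$ times the optimum. This does not bound the price of stability, because other equilibria can be cheaper.

The bound $\beta(n,\alpha)$ for altruistic players was obtained by Elias et al. (2010) and, in an equivalent model, by Chen et al. (2011).

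Several ingredients of our construction have earlier sources. Groups of very different sizes are used in the spirit of Kawase and Makino. The harmonic discounts in our gates come from the directed example of Anshelevich et al. The logarithmic inefficiency of greedy Steiner trees goes back to Imase and Waxman (1991). Lines are used as sets with small intersections, as in Nisan and Wigderson (1994).

## 2 Selfishness Function

### 2.1 Definition

A **multicast game** $G$ consists of a connected undirected graph with edge costs $c_e>0$ (also called lengths), a root $r$, and $n$ players. Each player has a terminal, which others may share, and chooses a simple path from it to $r$. The **load** $x_e$ is the number of users of $e$. A player's cost is the sum of $c_e/x_e$ over her path. The social cost $SC$ is the total cost of the used edges, and $\mathrm{OPT}$ is its minimum.

In $G(\alpha)$, where $\alpha\ge0$, each player minimizes her cost plus $\alpha\,SC$. All equilibria in this paper are pure Nash equilibria. The **selfishness function** $f_G(\alpha)$ is the least social cost of an equilibrium of $G(\alpha)$, divided by $\mathrm{OPT}$. Let $F(n,\alpha)$ be its supremum over all multicast games with $n$ players.

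**Theorem 1.** *Uniformly for all $n\ge1$ and $\alpha\ge0$,*
$$F(n,\alpha)=\Theta\big(1+\log\beta(n,\alpha)\big).$$
*In particular, the price of stability of undirected multicast games is $\Theta(\log\log n)$.*

Consequently $F(n,\alpha_n)$ is bounded iff $\alpha_n=\Omega(\log n)$. So to guarantee constant inefficiency, undirected multicast games need the same order of altruism that suffices for all fair cost sharing games.

### 2.2 Properties

Put $\sigma(1):=1+\alpha$ and $\sigma(x):=1/x$ for $x\ge2$. A unilateral deviation in $G(\alpha)$ changes the player's objective by exactly the change of $\sum c_e\sigma(x_e)$ over her path. We say that she **pays** this sum.

Let $w(0):=0$ and $w(x):=\sigma(1)+\dots+\sigma(x)=\alpha+H_x$. Then $w$ is concave and subadditive, and $\Phi:=\sum_e c_ew(x_e)$ is an exact potential (Rosenthal, 1973).

**Lemma 1.** *In an equilibrium of $G(\alpha)$, two paths that meet in a vertex coincide from there on.*

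*Proof.* Suppose that they continue with different paths $S$ and $S'$. The first player can replace $S$ by $S'$ and erase cycles. So
$$\sum_{e\in S\setminus S'}c_e\sigma(x_e)\le\sum_{e\in S'\setminus S}c_e\sigma(x_e+1)<\sum_{e\in S'\setminus S}c_e\sigma(x_e).$$
The second player gives the opposite inequality. ∎

Thus an equilibrium is a tree. We call the direction towards $r$ *down*. The **price** of a used vertex is the sum of $c_e\sigma(x_e)$ along its path to $r$. The **offer** to a player at a vertex is the least she would pay for a path from there to $r$, given the paths of the others.

**Proposition 1.** $F(n,\alpha)\le32\,(1+\log_2\beta(n,\alpha))$.

*Proof.* Take a minimizer of $\Phi$, which is an equilibrium, and an integer $k\ge1$. List the players along a tour from $r$ that traverses each edge of an optimal tree twice. Cut the list into blocks of $b:=8k$ players.

Each full block picks one member uniformly at random. All its members walk along the tour to her and then follow her path. A final incomplete block walks along the tour to $r$. Cycles are erased.

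Let $Y_e$ be $b$ times the number of picked players whose original path contains $e$. The blocks use disjoint parts of the tour, so minimality and subadditivity give
$$\sum_e c_ew(x_e)\le\sum_e c_e\,\mathbb E\,w(Y_e)+2w(b)\,\mathrm{OPT}.$$
Since $\mathbb EY_e\le x_e$, concavity gives $\mathbb E\,w(Y_e)\le w(x_e)$. Further $w(b)\le w(k)+\ln8\le4w(k)$. So for $x_e\le k$ we have
$$\mathbb E\,w(Y_e)\le x_ew(b)/b\le x_ew(k)/(2k)\le w(x_e)/2.$$
Hence $\sum_{x_e\le k}c_ew(x_e)\le16\,w(k)\,\mathrm{OPT}$. For each $i\ge0$, the edges with $2^i\le w(x_e)/(1+\alpha)<2^{i+1}$ therefore cost at most $32\,\mathrm{OPT}$. Summing over $i$ proves the claim. ∎

## 3 An Enforcement Result

### 3.1 Layered Networks

A **layered network** is a connected graph $\Gamma$ with positive edge lengths and a vertex $o$, together with a non-empty family of paths, called **arcs**, for each level $j=1,\dots,L$. Put $T_0:=\{o\}$. An arc of level $j$ leads from its **terminal** to a vertex of $T_{j-1}$ and is otherwise disjoint from $T_{j-1}$. The union of $T_{j-1}$ and these arcs is $T_j$.

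The **cell** of an arc $A$ of level $j$ is the component of $\Gamma-V(T_{j-1})$ containing its terminal, together with the edges joining this component to $T_{j-1}$. For $v\in A$ let $d(v)$ be the distance along $A$ from $v$ to its end, and put $d:=0$ on $T_{j-1}$. The network is **$\varepsilon$-robust** if the following hold.

- **(R1)** Different arcs of the same level have different cells.
- **(R2)** Let a path in the cell of $A$ join two vertices $v,v'$ of $A\cup T_{j-1}$, with no edge in $A$ and no inner vertex in $A\cup T_{j-1}$. Then its length is at least $(1+\varepsilon)|d(v)-d(v')|$.

By (R2), the function $(1+\varepsilon)d$ extends to a **height** function on the cell that is 1-Lipschitz on the edges outside $A$. Indeed, take as the height of $v$ the minimum of $(1+\varepsilon)d(u)+\mathrm{dist}(u,v)$ over $u\in A\cup T_{j-1}$, measuring distances in the cell without the edges of $A$. We interpolate heights linearly along edges.

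**Theorem 2.** *For every $\varepsilon\in(0,1]$ there is a constant $C$ with the following property. Let $\Gamma$ be an $\varepsilon$-robust layered network with $L$ levels. Let $M$ bound its number of edges, its total length and the reciprocal of each edge length. Let $S$ be the least cost of a tree connecting $o$ and all terminals. Then for every $\alpha\ge0$ there is a multicast game $G$ with*
$$\ln n\le C^LM^{100}(1+\alpha)\qquad\text{and}\qquad f_G(\alpha)\ge\frac{c(T_L)}{S+2}.$$

Intuitively, the terminals carry groups whose sizes fall so quickly from level to level that each group, acting as one, would choose its arc. The theorem obtains this outcome from unilateral deviations alone. Its proof occupies the rest of this section.

### 3.2 Residents and Visitors

Put $\gamma:=\varepsilon/100$ and $K:=\lceil10/\gamma\rceil$. We increase $M$ so that it is an integer, satisfies $M^{100}\ge\alpha/\gamma$, and exceeds a sufficiently large constant depending only on $\varepsilon$. For $0\le j\le L$ put
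$$h_j:=K^{L-j}M^{100},\quad k_j:=\lceil e^{h_j}\rceil,\quad Z:=h_0^5,\quad\ell:=M^{-10},\quad\Delta:=k_0^{-3}.$$
Then $\alpha\le\gamma h_j$ and $\ln Z\le M^2$. Also, $k_j$ exceeds any fixed power of $M$, $h_j$ and $Z$. We use these facts without mention.

The game has $q^2$ **copies** of $\Gamma$, indexed by $a=(a_1,a_2)\in\{1,\dots,q\}^2$, where $q$ is chosen at the end. We call $a_1$ the **row** of $a$. In each copy, $o$ is joined to $r$ by an **entry edge** of cost 1. There are $k_0$ **residents** at $o$, and $k_j$ residents at the terminal of each arc of level $j$. Let $N_0\le2k_0$ be the number of residents of a copy.

A **visitor** has a terminal of her own, with one home edge and some access edges. The home edge leads to $r$, either directly or through a small shared tree. An access edge leads to a **port**, which is a point of a copy (we subdivide edges as needed), or to a **gate**, which is a new vertex attached to a port by one edge. All edges at visitors' terminals have costs between $\Lambda/(2+2\alpha)$ and $2\Lambda$, for a large number $\Lambda$.

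Deleting $r$ and the visitors' terminals leaves two kinds of components: copies with their gates, and home trees. Each component will be joined to $r$, will have total cost $k_0^{O(1)}$, and will contain or be adjacent to the terminals of $k_0^{O(1)}$ players. These bounds will not depend on $q$.

**Lemma 2.** *For a suitable $\Lambda=k_0^{O(1)}$, no equilibrium path has a visitor's terminal as an inner vertex.*

*Proof.* Otherwise choose a used edge that enters a visitor's terminal and has no such edge above it in the tree. Its users all come from one component or from adjacent terminals, so they number $k_0^{O(1)}$. Each could reach $r$ inside that component and pay only $k_0^{O(1)}$. For large $\Lambda$ this is less than her share of the edge. ∎

So a visitor is either **at home** or **out** in one copy, and she is the only user of her first edge. We can thus adjust what she pays for each option by any constant that is small compared to $\Lambda$.

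We arrange that she pays $\Lambda$ plus a **shift** for going home. For going out she pays $\Lambda$ minus a **base reserve**, plus the price of her port. Her **reserve** is her base reserve plus her shift. The shift is 0 if her home edge ends in $r$. For visitors with direct access to ports, an equilibrium satisfies:

- **(V1)** If she is out, the price of her port is at most her reserve.
- **(V2)** If she is at home, the offer at each of her ports is at least her reserve.

If her base reserves are all equal and she is out, then her price is also at most the offer at any of her ports.

**Gates.** A gate has an ordered list of members, and its edge has a cost $c$. We lower what the $i$th member pays for her access edge by a further $c\,\sigma(i)$.

**Lemma 3.** *Suppose that $c$ exceeds the squared length of the list times the largest possible reserve of a member. Then in an equilibrium the users of the gate form an initial part of its list. (V1) holds for the last user, and (V2) holds for the next member.*

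*Proof.* Let the last user have position $i$. If there are only $x<i$ users, she pays an extra $c(\sigma(x)-\sigma(i))\ge c/i^2$ and prefers to go home. So there are $i$ users. The discount then cancels her share of the gate edge, and it would do the same for the next member. ∎

**Teams.** A team consists of a **guard**, a **sensor** and $b\ge0$ ordered **builders**, and it has a **fee** $t>0$. The sensor and the builders have direct access to ports, and the builders have base reserve 0.

The home tree of a team is a path $u,u',r$. The home edges of the guard and the sensor end in $u$, and those of the builders in $u'$. Another $N:=\lceil3(b+2)/\gamma\rceil$ players have terminal $u'$. The edge $uu'$ costs 2, and $u'r$ costs $t(N+b+2)^2$.

If $A$ other members are out, a member at home pays $\psi(A):=t(N+b+2)^2/(N+b+2-A)$ for $u'r$. The increments of $\psi$ lie in $[t,(1+\gamma)t]$. We choose the home edges so that the shifts are as follows.

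- Guard: $\psi(A)-\psi(0)$, plus $1+2\alpha$ if the sensor is out.
- Sensor: $\psi(A)-\psi(1)$, minus $1+2\alpha$ if the guard is at home.
- The $i$th builder: $\psi(A)-\psi(i)$.

**Lemma 4.** *Suppose that the sensor's base reserve plus $(1+\gamma)bt$ is less than 1. In an equilibrium:*

1. *The sensor is out only if the guard is, and a builder is out only if the sensor is.*
2. *The guard's shift is non-negative, and it is 0 if the sensor is at home.*
3. *If the guard is out, the sensor's shift lies in $[0,(1+\gamma)bt]$.*
4. *A builder's reserve is at most $(1+\gamma)bt$. It is at least $t$ if the sensor and all earlier builders are out.*

*Proof.* If the guard is at home, the sensor's reserve is negative. If the sensor is at home and the $i$th builder is the last one out, then $A\le i$ for her, so her reserve is at most 0. Prices are positive, so (V1) gives the first claim. The others follow from the formulas for the shifts. ∎

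### 3.3 The Visitors of One Level

Each level $j\ge1$ has its own visitors. Fix $j$ and put
$$h:=h_j,\quad k:=k_j,\quad\theta:=\frac{\ell}{4k},\quad\eta:=\frac{(1+10\gamma)\theta}{h},\quad\kappa:=\frac{k}{M^{13}},\quad\nu:=k^\gamma .$$

The **trunk** is $T_{j-1}$ together with the entry edge. Consider an edge of a level-$j$ cell that is not on the arc. At each of its endpoints on the arc or the trunk, cut off a piece of length $\ell$. Such a piece is a **spur**, and the cut point is its **tip**. What remains of the edge is a **side edge**, of length at least $1/(2M)$.

The arcs of level $j$ and the spurs form the **target forest**. Each of its points has a **target path**, which runs through this forest to the trunk and then along the trunk to $r$. A path from such a point that follows the trunk once it reaches it is either the target path or contains a side edge.

We first describe the roles of the teams in one copy, and then how teams are shared among copies.

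**Sensors.** From each side edge remove a **margin** at both ends, of length $\ell/10$ at a tip and $\eta\kappa$ elsewhere. The rest is its **working interval**. There are three kinds of sensors.

- A **leader** has one port, base reserve $\theta$ and no builders. The leaders' ports are evenly spaced along each working interval, including both ends, with spacing in $[\eta/\gamma,2\eta/\gamma]$.
- There are $\lfloor\gamma/(3M\eta)\rfloor$ **general sensors**, with base reserve $\gamma\theta$. Each has one port in every working interval, and these ports are spaced $\eta/\gamma$ apart.
- Each cell has a **height sensor**, with base reserve $\gamma\theta$, for every positive multiple $z$ of $\eta$ that is below the height of the terminal and differs by more than $3\ell$ from the heights of all vertices of the cell. Her ports are all points of height $z$ on the side edges of the cell. They lie in working intervals.

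There are at most $kZ$ sensors. A stretch of length $s$ of a side edge contains at most $3+(1+2\gamma)s/\eta$ of their ports.

**Segments.** On each edge of the target forest that ends on the trunk, the last piece of length $1/Z$ is a **zone**. We cut the rest of the forest into segments. The spurs, and the lowest piece of length $\ell$ of each arc edge, are cut into **short segments** with lengths in $[\zeta/2,\zeta]$, where $\zeta:=1/(M^2h)$. The remaining parts of the arc edges are cut into **long segments** with lengths in $[1/(10M),1/(5M)]$.

Number the segments $e_1,\dots,e_U$ so that on every target path lower segments come first. Then $U\le5h/M^7$. Put
$$m_u:=kZ^{3(U-u+1)}\quad(0\le u\le U),\qquad t_0:=\frac{7h}{Zm_0}.$$
We have $\ln(m_0/k)\le h/M^4$. Hence
$$w(x)+2\le(1+2\gamma)h\qquad\text{for all }x\le8m_0h_0.\tag{1}$$

**Builders.** Each builder has one port in a copy. There are four kinds.

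- **Pilots.** Every edge of $T_{j-1}$ has ports at the distances $\Delta,2\Delta,4\Delta,\dots$ from its lower end, up to $\ell$. Each port has $kM^{14}$ pilots, with fee $t_0$.
- **Starters.** Each zone has one starter, with fee $t_0$, at each distance $s_i:=Z^{-1}(1+1/m_0)^{i-I}$ from the trunk, for $1\le i\le I$. Here $I\le8m_0h_0$ is least with $s_1\le\Delta$.
- **Pavers.** Segment $e_u$ has $m_u$ pavers at spacing $\eta_u:=c(e_u)/m_u$, the last at its upper end. Their fee is $t_u:=\eta_u(w(m_u)+2)$.
- **Crowds.** If the lower end of $e_u$ is a vertex of $\Gamma$, a crowd of $Zm_u$ builders has its port there. The fee of the $i$th is $\min\{\gamma\theta,2M/i\}$, rounded up to the form $\gamma\theta/2^l$.

The builders are ordered as follows: pilots, starters, the crowd of $e_1$, the pavers of $e_1$, the crowd of $e_2$, and so on. Within each kind, lower ports come first. All fees lie in $[k^{-3/2},\gamma\theta]$, and
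$$t_{u'}\le 2h/m_{u'}\le\eta_u\qquad\text{for }0\le u'<u.\tag{2}$$

A **squad** is the set of all pilots, the starters of one zone, the pavers of one segment, or the members of one crowd with equal fee. We split each squad with fee $t$ into groups of $\lfloor(1-\gamma)\theta/((1+\gamma)t)\rfloor$ consecutive builders, of which the last may be smaller. Each group will be the builders of one team. It has at most $\sqrt k$ members.

**Lemma 5.** *The groups can be assigned to distinct sensors so that the pavers of a long segment get height sensors of their cell with heights inside that segment, and all other builders get general sensors.*

*Proof.* The fees of a full group add up to at least $(1-3\gamma)\theta$.

By (1), the pavers of a long segment of length $c$ have total fee at most $(1+2\gamma)hc$. They form at most $(1+20\gamma)c/\eta$ groups. The heights in the segment fill an interval of length $(1+100\gamma)c$, of which at most $6\ell(M+1)$ is excluded. So at least $(1+50\gamma)c/\eta$ height sensors are available.

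The fees of the pilots and starters total at most 2. Those of the pavers of short segments total at most $2M\ell\cdot2h$. There are at most $2M$ crowds, each with total fee at most $8h/M^3$. Altogether this is at most $20h/M^2$, in at most $h^2$ squads. So these builders form at most $25h/(M^2\theta)+h^2$ groups. There are at least $\gamma h/(4M\theta)$ general sensors, which is more. ∎

Teams without builders get the fee $\gamma\theta$. By Lemma 4, *the reserve of every sensor and every builder is at most $\theta$.*

**Sharing the teams.** Number the team roles just described by $\rho=1,\dots,J$, where $J\le kZ$. For each role there are $q(J+1)$ teams, labelled $(\rho,1),\dots,(\rho,q(J+1))$. In copy $a$, role $\rho$ is played by team $(\rho,a_1\rho+a_2)$, and only that team has access edges for this role in $a$. Two copies in the same row share no team. Two copies in different rows share at most one.

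**The gates of the level.**

- Every copy has a **team gate** at $o$. Its list consists of the **key** of the row, a visitor common to all copies in that row, followed by the guards of the $J$ teams of the copy. The $i$th member has base reserve $1/(N_0+k+i)$.
- Every tip $v$ of every copy has a **probe gate**. Its list consists of $B:=kM^{13}$ visitors, called **probes**. The second probe depends only on the row, and the others are common to all probe gates of the level. The $i$th probe has base reserve $\lambda_v/(k+i)+k^{-5}$, where $\lambda_v$ is the length of the target path from $v$ to the trunk.

The home edges of the key and the second probe of a row end in a common vertex, which is joined to $r$ by an edge of cost $D$. The probe's shift is 0 if the key is at home and positive otherwise. The key's shift is 0 if the probe is out and $-(\frac12+\alpha)D$ otherwise. The other probes have home edges to $r$.

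We first choose the cost $c$ of the team gates as in Lemma 3. We then put $D:=4(1+\alpha)c+4$. This outweighs any gain from a team gate, so *a key is out only if the second probe of her row is out*. Finally we choose the cost of the probe gates as in Lemma 3. All these numbers are $k_0^{O(1)}$.

At most $17Mm_0h_0\le k^2$ visitors of level $j$ have access to a given copy. This confirms the bounds assumed before Lemma 2. It also shows that at most $\nu-2$ players of levels greater than $j$ can be in a copy. We call these players **light**.

### 3.4 The Equilibria

Fix an equilibrium of $G(\alpha)$. We prove the following statement by induction on $j$.

> $(*)_j$ All visitors of levels at most $j$ are at home, and in every copy the residents of these levels follow $T_j$ and the entry edge.

Lemma 2 gives $(*)_0$. Assume $(*)_{j-1}$ for the rest of this subsection. Unless called light, visitors are those of level $j$.

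Every trunk edge has load at least $k^{10}$, and a path that reaches the trunk follows it. Paths from ports have length at most $2M$. So prices on the trunk are at most $2M/k^{10}$.

The first probe heads every probe list, so at most one probe gate is used. Hence at most one second probe and one key are out, and at most one team gate is used. If both gates are used, they are in the same row.

We first show that no sensor is out. In Lemmas 6–10 we assume that one is. Her guard is then at the team gate of some copy $a$, and every sensor or builder who is out belongs to a team of $a$. From now on sensors and builders are those of these teams.

**Lemma 6.**

1. *If a sensor or builder is in a copy $a'\ne a$, then $a'$ contains at most $1+\sqrt k$ visitors. In its cells, a point at distance $s$ from the trunk has price at least $s/(2k)$.*
2. *Every sensor who is out is in $a$. The copy $a$ contains at least $2k$ visitors apart from those at its team gate.*
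3. *All guards of $a$ are out.*

*Proof.* (1) The copy $a'$ shares a team with $a$, so it lies in another row and contains no probes. Its visitors belong to the one shared team. Hence all loads in its cells are at most $k+\nu+1+\sqrt k\le2k$.

(2) Sensors' ports are at distance at least $\ell$ from the trunk, so in $a'$ they have price at least $2\theta$. This contradicts (V1). In $a$, a sensor pays at most $\theta=\ell/(4k)$, so some edge of a cell has load at least $4k$. At most $k+\nu$ of its users are residents or light.

(3) Otherwise let the next guard have position $i$. By (2) her offer is at most $1/(N_0+2k+i)$, which is below her reserve. ∎

A **route** is the path in $a$ of a resident of level $j$, of a builder, or of a probe when at least three probes are out. A **detour** is a maximal run of consecutive side edges on a route. It starts and ends at tips.

A route starts on the target forest or the trunk, at a price of at most $2M/k$. For probes this follows from (V1) for the last one, whose shift is 0. If a route has a side edge, it enters the first one through a margin of length $\ell/10$. At the end of this margin the load is therefore at least $k\ell/(20M)\ge\kappa$. Thus:

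> At least $\kappa$ players enter each working interval of a route from above. $\quad$ (3)

The next lemma says that sensors cannot sustain themselves without a route.

**Lemma 7.** *Some route passes through the port at which a sensor is out.*

*Proof.* Choose a sensor who is out and has no other such sensor strictly above her in the tree. Suppose that no route passes through her port. Her path continues along her side edge for a distance of at least $\eta\kappa$. At distance $s$ from her port, the load is at most $\nu+3+(1+2\gamma)s/\eta$. So her price is at least
$$\int_0^{\eta\kappa}\frac{ds}{\nu+3+(1+2\gamma)s/\eta}\ \ge\ \frac{\eta}{1+2\gamma}\ln\frac{\kappa}{\nu+3}\ \ge\ \frac{(1-2\gamma)\eta h}{1+2\gamma}\ >\ \theta.$$
This contradicts (V1). ∎

Conversely, sensors spread along a route.

**Lemma 8.**

1. *Suppose that all leaders of a side edge of a route are out. Then the price is less than $\gamma\theta$ on its working interval and below it, and all sensors with a port on this edge are out.*
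2. *Suppose that a sensor port on a route has price at most $\theta$. Then all leaders on its detour and on all later detours are out.*

*Proof.* (1) The edge has between $\gamma/(6M\eta)$ and $M/\eta$ leaders. So the price of its last port is at most $12M^2\eta/\gamma$. By (3), the working interval adds at most
$$\frac{2\eta}{\gamma}\sum_{i\le M/\eta}\frac1{\kappa+i}\le\frac{4\eta}{\gamma}\ln h.$$
The sum of the two bounds is less than $\gamma\theta$. By Lemmas 4 and 6 every sensor has reserve at least $\gamma\theta$, so (V2) gives the claim.

(2) For a visitor at home, the offer at a used vertex is strictly less than its price. So all leaders at or below the given port are out. Let $y$ be the highest leader port of the detour from which on all leaders are out. Its price $p$ is at most $\theta$. Suppose that the detour has a preceding leader port $y'$. Its leader is at home.

Suppose first that $y'$ and $y$ are on the same side edge. By the Cauchy–Schwarz inequality, the offer at $y$ falls short of $p$ by at least $\sum c_e/(x_e(x_e+1))\ge p^2/(4M)$, where the sum is over the path from $y$. By (3), the offer at $y'$ is then at most
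$$\theta-\frac{\theta^2}{4M}+\frac{2\eta}{\gamma\kappa}<\theta.$$
Here we used $\theta\kappa=1/(4M^{23})$ and $\eta\le2\theta/M^{100}$.

Otherwise all leaders on the edge of $y$ are out, and two margins of length $\eta\kappa$ separate $y'$ from $y$. By (1) and (3), the offer at $y'$ is at most $\gamma\theta+2\eta<\theta$. Both cases contradict (V2). ∎

Call a used point of the target forest of $a$ **proper** if its path is its target path. Points of the trunk are proper as well. A builder in $a$ is proper if her port is.

A builder whose sensor is out must leave home if all earlier builders of her squad have left and her offer is below her fee (Lemma 4). She might, however, prefer another copy. The pilots and starters serve to prevent this near the trunk.

**Lemma 9.** *Suppose that all general sensors are out. Then all pilots and starters are in $a$ and proper, and the upper end of every zone has price at most $t_0$.*

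*Proof.* We treat these builders in their order. For each we compare her offer in $a$ with what she would pay in another copy $a'$. By Lemma 6, the entry edge favours $a$ by at least
$$\frac1{N_0+k}-\frac1{N_0+2k}\ge k_0^{-2}.$$

Consider an edge $e$ of $T_{j-1}$ that is used by $X$ residents of levels less than $j$. Its load in $a'$ is at most $X+x$, where $x:=2Mk$. Put $m:=kM^{14}$, so that $2x\le m\le X$. Suppose that the $m$ pilots at distance $s$ from the lower end of $e$ are in $a$. Then any lowest piece of $e$ of length between $s$ and $2M^{11}s$ favours $a$, because
$$s\Big(\frac1{X+x}-\frac1{X+m}\Big)\ge\frac{sm}{4X(X+x)}\ge2M^{11}s\Big(\frac1X-\frac1{X+x}\Big).$$
This covers the step to the next port. For the last port, where $s\ge\ell/2$, it covers the whole edge. The piece below the first port favours $a'$ by at most $\Delta<k_0^{-2}$. Offers on the trunk are below $t_0$. By induction all pilots are in $a$. Moreover, the path from any vertex of $T_{j-1}$ favours $a$ by at least $k_0^{-2}$.

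Now consider the $i$th starter of a zone, and assume that the earlier ones are in $a$ and proper. For the part of her target path inside the zone she would pay at most
$$(1+\alpha)\Delta+s_i\,w(I)/m_0.$$
By (1) her offer in $a$ is less than $t_0$, so she is out.

In $a'$ she would either go down the zone or use a side edge. In the first case she would pay at least $s_i/(2k)$ in the zone. This is worse than her offer in $a$, since $w(I)/m_0<1/(2k)$ and $(1+\alpha)\Delta<k_0^{-2}$. In the second case she would pay at least $1/(4Mk)>t_0$. So she is in $a$.

Finally, every load in a cell of $a$ is at most $20Mm_0h_0$. On a side edge she would thus pay at least $1/(40M^2m_0h_0)>t_0$. So she is proper. ∎

**Lemma 10.** *Suppose that the sensors assigned to the pavers of $e_u$ are out, and that all builders in $a$ who precede these pavers are proper. Suppose also that the lower end of $e_u$ is proper and has price at most $\eta_u$. Then the upper end of $e_u$ is proper and has price at most $t_u$.*

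*Proof.* Write $m:=m_u$. Let $v_0$ be the lower end and let $v_1,\dots,v_m$ be the ports. Assume that the first $i-1$ pavers are in $a$ and proper. The offer to the $i$th in $a$ is then at most
$$P:=\eta_u(w(m)+1)<t_u.$$
In another copy she would pay at least $1/(2kZ)>t_u$, by Lemma 6. So she is in $a$, and her price is at most $P$.

Suppose that she is not proper. Then her path runs up to $v_m$ and later along a side edge. Let $x$ be the number of pavers of $e_u$ who are in $a$ at $v_i,\dots,v_{m-1}$. Earlier builders use no side edge. The paver at $v_m$, the later builders, the sensors, the probes, the light players and the residents of the cell together number at most $m/Z$. So the side edge has load at most $x+m/Z$. There are three cases.

- If $e_u$ is short, the side edge costs her at least $1/(4Mm)>2h\zeta/m\ge t_u$.
- If $x\le m/Z$, it costs her at least $Z/(4Mm)>2h/m\ge t_u$.
- Let $e_u$ be long and $x>m/Z$. No light player has a port in the interior of $e_u$, because the pilots of later levels stay within distance $\ell$ of the lower ends of edges. The piece between $v_{i-1}$ and $v_i$ is unused, since $v_{i-1}$ is proper. So only the $x$ pavers use the part from $v_i$ to $v_m$, and she pays at least $\eta_uw(x)$ for it. The side edge is more than twice as long as $e_u$ and has load at most $2x$. It therefore costs her more than
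$$\eta_u\,\frac mx\ \ge\ \eta_u\Big(1+\ln\frac mx\Big)\ \ge\ \eta_u\big(1+w(m)-w(x)\big).$$

In each case her price exceeds $P$, a contradiction. So all pavers are in $a$ and proper. The last one has her port at $v_m$. ∎

**Lemma 11.** *No sensor of level $j$ is out.*

*Proof.* Suppose that one is. We first find an endpoint $y$ of a segment that lies on a route, is not proper, and has two further properties. Here $R$ denotes the path from $y$.

- (a) All leaders on the side edges of $R$ are out.
- (b) For each segment on the target path of $y$, the builders in $a$ who precede its pavers are proper.

Suppose that all builders in $a$ are proper. Take the route from Lemma 7 and let $y$ be the start of its last detour. Then (a) holds by Lemma 8, and (b) is trivial.

Otherwise take the first builder in $a$ who is not proper. Her price is at most $\theta$, so by Lemma 8 all leaders on her route and all general sensors are out. By Lemma 9 she is a paver or belongs to a crowd. Let $y$ be the first endpoint of a segment on her path. It is not proper, and (a) and (b) hold.

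Since $y$ is not proper, $R$ contains a side edge. By (a) and Lemma 8, all sensors with a port on a side edge of $R$ are out. This includes all general sensors, so Lemma 9 applies.

We now go through the segments $e_u$ on the target path of $y$, from the lowest to the highest. We show that

> the upper end of $e_u$ is proper, and either its price is at most $t_u$ or $R$ runs down $e_u$.

The lower end $v$ of $e_u$ is proper, by the previous step or by Lemma 9. If $R$ runs down $e_u$, the claim follows. So assume that it does not. We verify the hypotheses of Lemma 10.

*The price of $v$ is at most $\eta_u$.* This follows from (2) if $v$ is the upper end of a zone, or if the previous step bounded its price. Otherwise $R$ runs down the previous segment but reaches $v$ from outside $e_u$. Then $v$ is a vertex of $\Gamma$, so $e_u$ has a crowd. Being proper, $v$ lies below the side edges of $R$, so its price is less than $\gamma\theta$. If the first $i-1$ members of the crowd are in $a$, the offer to the $i$th is less than $\min\{\gamma\theta,2M/i\}$. In another copy she would pay at least $1/(2Mk)>\theta$. So the whole crowd is in $a$, and the price of $v$ is at most $2M/(Zm_u)\le\eta_u$.

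*The sensors assigned to the pavers of $e_u$ are out.* If $e_u$ is short, they are general sensors. If $e_u$ is long, consider one of them, with height $z$. The path $R$ starts above height $z$ and reaches height 0, so it descends through height $z$. It does not do so on a spur, since $z$ is more than $3\ell$ away from the heights of all vertices. It does not do so on the arc, since it does not run down $e_u$. So it does so on a side edge, at a port of this sensor. Hence she is out.

Together with (b), Lemma 10 now gives the claim for $e_u$. For the highest segment the claim says that $y$ is proper, a contradiction. ∎

**Lemma 12.** *The statement $(*)_j$ holds.*

*Proof.* By Lemmas 11 and 4, all sensors and builders are at home, and all guards have shift 0. A key who is out has shift 0 as well.

Suppose that a team gate has $i\ge1$ users. By (V1) for the last one, its entry edge has load at least $N_0+k+i$. So this copy contains at least $k-\nu\ge3$ probes. It follows that the last user of a probe gate always has shift 0: if she is the second probe, then no team gate is used and her key is at home.

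Call a tip **triggered** if the level-$j$ residents of its cell pass through it and then follow its target path. Suppose that the probe gate at $v$ has $i\ge1$ users. We claim that $v$ is triggered.

Suppose not. All loads in the cell are at most $k+\nu+i$. If the path from $v$ is the target path, then the spur has load at most $\nu+i$. Otherwise the path contains a side edge. The height of $v$ is at least $(1+\varepsilon)(\lambda_v-\ell)-\ell$, and heights change at rate at most $1+\varepsilon$ on the arc and at most 1 elsewhere. So the path has length at least $\lambda_v-2\ell+\varepsilon/(4M)\ge\lambda_v+\ell$ in the cell. In both cases the price of $v$ is at least
$$\frac{\lambda_v}{k+\nu+i}+\frac{\ell k}{(k+\nu+i)^2}\ \ge\ \frac{\lambda_v}{k+i}+\frac{\ell k/4-M\nu}{(k+i)^2}\ >\ \frac{\lambda_v}{k+i}+k^{-5}.$$
This contradicts (V1), so $v$ is triggered.

At a triggered tip, the offer to the next probe, with position $i'$, is at most $\lambda_v/(k+i')+2M/k^{10}$. This is below her reserve. So all $B$ probes are at $v$. No other copy can then use its team gate, and (V2) forces all members of the team gate of this copy out.

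Consider the last leader on the side edge by which the residents reach $v$. Her reserve is $\theta$, and her offer is at most $\ell/(10k)+2M/B<\theta$. So she is out, contradicting Lemma 11.

Hence no probe gate and no team gate is used, and all visitors of level $j$ are at home. By (V2) for the first probe, no tip is triggered. But if residents of level $j$ used a side edge, the end of their last one would be a triggered tip. So they follow their arcs. ∎

*Proof of Theorem 2.* By $(*)_L$, every equilibrium costs at least $q^2c(T_L)$.

For comparison, let all visitors stay at home and let the residents of each copy use a cheapest tree. There are $q\,k_0^{O(1)}$ visitors and home trees, each of cost $k_0^{O(1)}$. For a suitable $q=k_0^{O(1)}$ their total cost is at most $q^2$. Then $\mathrm{OPT}\le q^2(S+2)$.

Finally, $n=k_0^{O(1)}$, so $\ln n=O(K^LM^{100})$. Our initial increase of $M$ multiplied $M^{100}$ by at most $1+\alpha$ times a constant depending on $\varepsilon$. ∎

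## 4 An Expensive Layered Network

It remains to find a robust layered network whose tree is expensive.

**Proposition 2.** *For every $g\ge1$ there is a $10^{-4}$-robust layered network with $L=20g$, $M=2^{O(g)}$, $S\le1$ and $c(T_L)\ge g/2$.*

The terminals lie on a line of length 1. Each arc begins with small excursions to both sides of its terminal. Later arcs end on these excursions, which makes them shorter than the way along the line. The proportions are chosen so that this advantage does not fade from one generation to the next.

*Proof.* Put $\mu:=1/1000$.

**Terminals.** The only **block** of generation 1 is $[0,1]$. A block $[p,p']$ of length $t$ and generation at most $g$ receives the 20 terminals
$$p+0.03\,it\quad\text{and}\quad p'-0.03\,it\qquad(i=1,\dots,10).$$
The two with $i=10$ are **major** and the others are **minor**. They cut the block into 21 blocks of the next generation: twenty of length $0.03t$ and a middle one of length $0.4t$. Each block of generation $g+1$ becomes an edge of the same length. These edges form the line. Every vertex will have a coordinate in $[0,1]$.

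**Heads.** The arc of a terminal $x$ begins with its **head**. List the blocks of generation at most $g$ with endpoint $x$ in order of non-decreasing length. For each, of length $t'$ say, the head has two edges of length $\mu t'$. The first leads to a new vertex, the **anchor** of $x$ for this block, whose coordinate is $x\pm\mu t'$ and lies inside the block. The second leads to a new vertex with coordinate $x$.

The points 0 and 1 have no heads. We identify them and their anchors with $o$, but keep the nominal coordinates for the ends of the edges at $o$.

**Arcs.** Consider a block $[p,p']$ of length $t$. After its head, the arc of the major terminal $x=p+0.3t$ passes through nine new **body vertices** with coordinates $p+0.03\,it$, for $i=9,\dots,1$. It ends in the anchor of $p$ for this block. The lengths of these edges are the differences of the coordinates. The arc of the other major terminal is symmetric.

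After its head, the arc of a minor terminal has one edge of length $0.01t$, which leads to the body vertex with the same coordinate.

Each generation takes 20 levels: the left major terminals, the right major terminals, and then the 18 minor positions one at a time. Every edge is at least as long as the difference of the coordinates of its ends.

**Size and cost.** There are $2^{O(g)}$ edges, each of length at least $\mu\cdot0.03^g$, and the total length is $O(g)$. The line gives $S\le1$. The two major arcs of a block of length $t$ have total length at least $t/2$. So each generation contributes at least $1/2$ to $c(T_L)$.

**Robustness.** The arcs and line edges created inside a block are attached to the rest of the network only at the endpoints of the block and their anchors. These vertices belong to earlier levels, and each level has only one arc per block. This gives (R1).

On either side of a terminal, successive blocks shrink by the factor $0.03$. This gives the following bounds for a terminal $x$ created in a block of length $t$.

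- The anchor for a block of length $t'$ is at distance at most $4\mu t'/0.97<5\mu t'$ from $x$ along the head.
- If $x$ is major, its head has length at most $2\mu\cdot0.43t/0.97<0.89\mu t$. So its arc has length at most $0.3t-0.11\mu t$.
- If $x$ is minor, its arc has length less than $0.011t$.

Consider a path as in (R2) for the arc of $x$. An end of the path on this arc is $x$, an anchor or a body vertex, since the other inner vertices have degree two.

If both ends are on the head, the later one is an anchor for a block of some length $t'$. The path contains the last edge of a major arc of that block. This edge has length $0.029t'>(1+\varepsilon)5\mu t'$, as required.

Next let $x$ be minor, and let the path lead from its head to $T_{j-1}$. The body vertex at which the arc of $x$ ends has no other edge into the cell. Every other possible end has a coordinate within $\mu t$ of a terminal of the block other than $x$, or of an endpoint of the block. So the path has length at least $0.03t-2\mu t$, which is more than twice the length of the arc.

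Finally let $x$ be major. By reflection we may assume that $x=p+0.3t$. The anchor at which its arc ends has no other edge into the cell. Hence an end of the path in $T_{j-1}$ has a coordinate that is either at most $p+0.03\mu t$ or at least $p+0.7t-\mu t$. This holds whether or not the other major arc of the block belongs to an earlier level. The coordinates on the head lie in $[x-0.03\mu t,\,x+0.4\mu t]$. Two cases remain.

- The path leads from the head to $T_{j-1}$. Then its length is at least $0.3t-0.06\mu t$. This exceeds the length of the whole arc by at least $0.05\mu t>10^{-4}\cdot0.3t$.
- One end $v$ is a body vertex. Let $v'$ be the other end and let $s$ be the difference of their coordinates. Then $|d(v)-d(v')|\le s+2\mu t$. The path contains an edge of length $0.01t$ along which the coordinate does not change, so its length is at least $s+0.01t$. The excess is at least $0.008t>10^{-4}\cdot0.3t$.

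Since $|d(v)-d(v')|\le0.3t$ in both cases, (R2) holds. ∎

*Proof of Theorem 1.* The upper bound is Proposition 1.

By Theorem 2 and Proposition 2 there is an absolute constant $C'\ge2$ with the following property. For all $g\ge1$ and $\alpha\ge0$, some multicast game with at most $\exp((1+\alpha)C'^{\,g})$ players has $f_G(\alpha)\ge g/6$. We can add further players, each with a private edge to $r$ of negligible cost.

Given $n$ and $\alpha$, let $g\ge1$ be largest with $(1+\alpha)C'^{\,g}\le\ln n$, and put $g:=0$ if there is none. Then $F(n,\alpha)\ge\max\{1,g/6\}$. Also $\beta(n,\alpha)\le2+C'^{\,g+1}$. This gives the lower bound. ∎

## 5 Extensions and Future Research Directions

### 5.1 Extensions

**Other models of altruism.** Chen et al. (2011) let a player minimize $1-\tau$ times her own cost plus $\tau$ times the social cost. For $\tau<1$ this is a positive multiple of her objective in $G(\alpha)$ with $\alpha=\tau/(1-\tau)$. In their model the worst-case price of stability of undirected multicast games is therefore $\Theta(1+\log((1-\tau)H_n+\tau))$.

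**Potential minimizers.** Proposition 1 holds for every minimizer of the potential. So for multicast games no other way of selecting an equilibrium improves the worst case by more than a constant factor. Broadcast games behave differently: their price of stability is constant, although their potential minimizers can be expensive.

### 5.2 Future Research Directions

**Arbitrary terminal pairs.** Our lower bound applies to all undirected network design games, so their price of stability is $\Omega(\log\log n)$. We do not prove a matching upper bound for this larger class.

**Constants.** We determined the order of the worst-case selfishness function, not its exact value. The constant in our lower bound is very small. It would be interesting to find the leading constant, and examples with far fewer players.

**Approximate equilibria.** The visitors react to tiny differences in cost, and the proof uses that equilibria are exact. We do not know whether the lower bound survives for $(1+\delta)$-approximate equilibria with a small fixed $\delta>0$.
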